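\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\ii}{\mathsf i}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bY}{\mathbf Y}
\newcommand{\Ts}{T_{\mathrm{sur}}}

\title{Global weak solutions and blow-up for the stochastic complex Ginzburg-Landau equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
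\maketitle

\begin{abstract}
We consider the renormalized cubic complex Ginzburg-Landau equation with space-time white noise on the three-dimensional torus, in the whole range of dissipative parameters. In the first half we construct global weak solutions. They come down from infinity in the scaling-critical space $\cC^{-1}$ and are regular outside a set of parabolic dimension less than one. In the second half we show that, for an open set of dissipative parameters, almost every realization of the noise admits solutions that blow up in every $\cC^\beta$ with $\beta>-1$. Thus the exponent $-1$ is optimal, and pathwise global well-posedness does not hold in the whole range.
\end{abstract}

\tableofcontents

\section{Introduction}

The complex Ginzburg-Landau (CGL) equation is a basic model for the competition between dispersion and dissipation \cite{AK02}. We study its stochastic version
\begin{equation}\label{cgl}
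\partial_tu=(\ii+\mu)\Delta u+\nu(1-|u|^2)u+\xi,\qquad t>0,\quad x\in\T^3,
\end{equation}
where $\xi$ is complex space-time white noise. Throughout, $\mu>0$ and $\Re\nu>0$. Solutions are distributions, and they are defined as limits of solutions of
\begin{equation}\label{rcgl}
\partial_tu^\epsilon=(\ii+\mu)\Delta u^\epsilon+\nu(1+C^\epsilon-|u^\epsilon|^2)u^\epsilon+\xi^\epsilon,
\end{equation}
with a smeared noise $\xi^\epsilon$ and a divergent constant $C^\epsilon$.

Hoshino, Inahama and Naganuma \cite{HIN17} proved convergence up to a random time, using the theories of \cite{Hai14,GIP15}. The local theory has since been developed for rougher noises \cite{MM26}. Hoshino \cite{Hos18} derived time-integrated a priori bounds and deduced global well-posedness for $\mu>1/\sqrt8$. For two dimensions see \cite{Tre19,Mat20,RZ25}.

For small $\mu$ there is a difficulty that has nothing to do with the noise. The noiseless equation has the scaling and the supercritical energy estimate of the three-dimensional Navier-Stokes equations. It has global weak solutions \cite{DGL94}, which are partially regular \cite{Yan99}. Self-similar singularities were found numerically by Plech\'a\v c and \v Sver\'ak \cite{PS01}, and established with computer assistance for $\Re\nu=0$ by Dahne and Figueras \cite{DF24}.

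The aim of this paper is to treat \eqref{cgl} with no restriction on $\mu>0$ and $\Re\nu>0$. There are two main results.
\begin{itemize}
\item The approximations \eqref{rcgl} converge along subsequences on the whole half-line. Each limit is bounded in $\cC^{-1}$ independently of its initial value. It is regular outside a closed set of parabolic box dimension at most
\[
1-2\mu\big(\mu+\sqrt{1+\mu^2}\big),
\]
and between singular times it is the solution of \cite{HIN17} (Theorem \ref{main1}). This number is negative exactly when $\mu>1/\sqrt8$, so the theorem contains that of \cite{Hos18}.
\item If $\Im\nu<0$ and both dissipations are weak, then almost surely some initial values lead to blow-up in every $\cC^\beta$, $\beta>-1$. For every fixed initial value, the tail of the $\cC^\beta$ norm of the solution decays at most polynomially (Theorem \ref{main2}).
\end{itemize}
We do not prove uniqueness after the first singular time. We also do not decide whether a \emph{fixed} initial value can blow up with positive probability.

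Both proofs start by writing a solution as an affine combination of three local solutions. The noise and the counterterm then cancel, and no new stochastic estimate is needed. This is a variant of the multiplicative transforms of Hairer-Labb\'e \cite{HL15} and Jagannath-Perkowski \cite{JP23}. Bounds that are local in space-time go back to Moinat-Weber \cite{MW20}. Comparing with the noiseless equation on small scales is the strategy of Chevyrev-Gubinelli \cite{CG25}, who assume a pointwise bound for that equation which is false here in general. Our partial regularity argument follows the ideas of \cite{CKN82,Lin98}. Singular times of SPDEs with more regular noise are studied in \cite{Agr26}.

The paper is arranged as follows. In Section \ref{s2} we state Theorem \ref{main1} precisely and introduce the change of variables. Section \ref{s3} contains the deterministic estimates, followed by the passage to the limit. In Section \ref{s4} we state and prove Theorem \ref{main2}, again with the deterministic part first. Appendix \ref{sA} constructs the self-similar profile used there.

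\medskip
Notations: We identify $\mathbf C$ with $\R^2$, so that $y\cdot y'=\Re(\bar yy')$ and real $2\times2$ matrices act on $\mathbf C$. Functions on $\T^3$ are periodic functions on $\R^3$. Constants may always depend on $\mu$ and $\nu$. For $z=(t,x)$ we put $\|z\|=|t|^{1/2}+|x|$, $Q_r(z)=(t-r^2,t)\times B_r(x)$, $Q_r=Q_r(0)$, and
\[
w^{z,r}(s,y)=r\,w(t+r^2s,x+ry).
\]

\section{Global solutions of CGL}\label{s2}

We begin with the first main result. Set
\[
a=\ii+\mu,\qquad \cL=\partial_t-a\Delta,\qquad N(u)=-\nu|u|^2u .
\]
We take $\xi^\epsilon$ and $C^\epsilon$ from \cite[Theorem 4.1]{HIN17}, so $\xi^\epsilon$ is a smooth cutoff of the spatial frequencies of $\xi$. Let $X^\epsilon$ and $X$ be the driving vectors of that paper, and $\|X\|_T$ the norm on $[0,T]$. We name only two of their components: the stationary solution $Z$ of $(\cL+1)Z=\xi$, and the continuous function $W$ which is the stationary solution with the Wick product of $Z^2\bar Z$ in place of $\xi$.

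A \emph{weak solution} of \eqref{rcgl} is a distributional solution $u$ on $(0,\infty)\times\T^3$ such that $u-Z^\epsilon\in L^2_tH^1_x\cap L^4_{t,x}$ locally in $t>0$, and such that $u$ is the classical solution with initial value $u_0$ for small $t$. Galerkin's method and the $L^2$ energy estimate provide weak solutions, as random variables on an extended probability space if necessary. Since $\Re\nu>0$,
\[
(y-y')\cdot(N(y)-N(y'))\le C|y'|^2|y-y'|^2 .
\]
By Gronwall's lemma, a weak solution which agrees with a bounded solution at some time agrees with it as long as the latter stays bounded. We call this weak-strong uniqueness.

Let $\cW(0)$ be the set of solutions of $\cL w=N(w)$ in $Q_1$ with $w\in L^4(Q_\rho)$ and $\nabla w\in L^2(Q_\rho)$ for all $\rho<1$. Put
\[
p_*=\sup\Big\{p\ ;\ \sup_{w\in\cW(0)}\|w\|_{L^p(Q_{1/2})}<\infty\Big\}.
\]
Lemma \ref{Lq} below shows that
\begin{equation}\label{pstar}
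p_*\ge4+2\mu\big(\mu+\sqrt{1+\mu^2}\big).
\end{equation}
The \emph{singular set} $\cS$ of $u$ consists of the points of $(0,\infty)\times\T^3$ having no neighborhood on which $u-Z$ is bounded. A time is \emph{singular} if it lies in the projection of $\cS$, and \emph{regular} otherwise.

\begin{theorem}\label{main1}
Let $\mu>0$, $\Re\nu>0$ and $u_0\in\cC^\eta$ with $\eta>-\frac23$. Let $\epsilon_n\downarrow0$, and let $u^n$ be any random weak solutions of \eqref{rcgl} with $\epsilon=\epsilon_n$. Then the laws of $(u^n,X^{\epsilon_n})$ are tight, the first component being taken in $\bigcap_{\beta<-1}C([0,\infty),\cC^\beta)$.

Let $(u,X)$ be any limit point, $T>1$ and $2<p<p_*$. The following hold almost surely with $K=C(1+\|X\|_{T+1})^m$, where $C$ and $m$ are deterministic and independent of $u_0$. In particular $K$ has all moments.
\begin{enumerate}[(1)]
\item $\|u(t)\|_{\cC^{-1}}\le Kt^{-1/2}$ for $0<t\le T$.
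\item On $(1/T,T)\times\T^3$ we have $\|u-Z\|_{L^p}\le K$, and there $\cS$ is covered by at most $Kr^{p-5}$ parabolic balls of radius $r$, for every $r\le1$.
\item If $t_0=0$ or $t_0$ is regular, then $u$ coincides with the maximal local solution of \cite{HIN17} started from $u(t_0)$. The survival time of that solution is the first singular time after $t_0$.
\item The equation also holds across $\cS$: in every sufficiently short standard frame (Section \ref{frames}), the coordinate of $u$ solves \eqref{weq} with $f=0$ in the sense of distributions.
\end{enumerate}
\end{theorem}

By (2), $\cS$ locally has parabolic box dimension at most $5-p_*<1$, and the singular times locally have box dimension at most $(5-p_*)/2$. If $p_*>5$, then $\cS$ is empty and the local solution is global. By \eqref{pstar} this is the case for $\mu>1/\sqrt8$.

\subsection{Results on Besov spaces}

We write $\cB^\alpha_p=B^\alpha_{p,p}$ and $\cC^\alpha=\cB^\alpha_\infty$. The paraproduct and duality estimates of \cite[Chapter 2]{BCD11} give
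\begin{align}
\|fg\|_{\cB_p^{-\alpha}}&\lesssim\|f\|_{\cC^{7/8}}\|g\|_{\cB_p^{-\alpha}},&&0<\alpha<\tfrac78,\label{B1}\\
\|fg\|_{\cB_p^{-\alpha'}}&\lesssim\|f\|_{\cC^{-\alpha}}\|g\|_{\cB_p^{\beta}},&&0<\alpha<\alpha'\wedge\beta,\label{B2}\\
|\langle f,g\rangle|&\lesssim\|f\|_{\cC^{-\alpha}}\Big(\|g\|_{L^1}+\sup_{|h|\le1}\frac{\|\delta_hg\|_{L^1}}{|h|^\beta}\Big),&&0<\alpha<\beta\le1,\label{B3}
\end{align}
where $\delta_hg=g(\cdot+h)-g$. If $p=\infty$, one may take $\alpha'=\alpha$ in \eqref{B2}. On time intervals of length at most one and for zero initial value,
\begin{equation}\label{B4}
\|g\|_{L^p\cB_p^{5/4}}\lesssim\|\cL g\|_{L^p\cB_p^{-3/4}},\qquad1\le p\le\infty .
\end{equation}
Indeed, $e^{ta\Delta}$ has norm at most $Ce^{-c4^jt}$ on the $j$-th Littlewood-Paley block, and it remains to use Young's inequality in time.

\subsection{Results on the local theory}

Fix $0<\kappa<\kappa'<\frac1{24}$ with $\eta_0:=-\frac23+\kappa'<\eta$. Note that $\eta_0<-\frac58$. We only use driving vectors which are realizations of $X^\epsilon$ or limits of such. Local solutions have the form $u=Z-\nu W+v_1+v_2$, where $(v_1,v_2)$ solves the paracontrolled system of \cite{HIN17}. Put $\mathcal V=\cC^{1-\kappa'}\times\cC^{3/2-2\kappa'}$.

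\begin{proposition}[{\cite[Sections 4.4, 4.5 and Theorem 5.9]{HIN17}}]\label{local}
\leavevmode
\begin{enumerate}[(1)]
\item $\|X\|_T$ has all moments, and $\|X^\epsilon-X\|_T\to0$ in every $L^m(\Omega)$.
\item From any time $t_0$ and any value in $\cC^{\eta'}$, $\eta'>\eta_0$, there is a maximal local solution $u\in C([t_0,\Ts),\cC^{\eta_0})$. For $X=X^\epsilon$ it is the classical solution of \eqref{rcgl}. The function $u-Z$ is continuous for $t>t_0$, and $\|u(t)\|_{\cC^{\eta_0}}$ is unbounded if $\Ts<\infty$. As functions of $X$ and of the initial value in $\cC^{\eta_0}$, $\Ts$ is lower semicontinuous and $u$ is continuous on compact subintervals. For small $t-t_0>0$, the pair $(v_1,v_2)(t)$ lies in $\mathcal V$ and is a continuous function of the same data.
\item Suppose that $\|(v_1,v_2)(t_0)\|_{\mathcal V}$ and $\|X\|_{t_0+1}$ are at most $M\ge2$. Then, for a fixed exponent $m$, the solution exists on $[t_0,t_0+M^{-m}]$. There $v_1+v_2$ has norm at most $M^m$ in $C_t\cC^{1-\kappa'}\cap C_t^{1/2}\cC^{-\kappa'}$, and depends continuously on the data in this norm.
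\end{enumerate}
\end{proposition}

In (2) we restart the system from $(u-Z+\nu W,0)$ when needed. This does not affect $u$, which is a limit of classical solutions.

Part (3) is \cite[Remark 4.28]{HIN17} with the constants made explicit. To see them, run the contraction in the space $\cL_T^{1-\kappa',1/2}\times\cL_T^{3/2-2\kappa',1/2}$ of that paper. In its notation, the estimates in the proofs of Lemmas 4.16, 4.21 and 4.24 bound $F$ in $\cC^{-1-\kappa}$, $G-G_6$ in $\cC^{-1/2-2\kappa}$ and $t^{\kappa'}G_6$ in $\cC^0$. These bounds and the Lipschitz constants are polynomials in the norms, and Proposition 4.9 there gains a factor $T^{(\kappa'-\kappa)/2}$.

\subsection{The equation in a frame}\label{frames}

Let $u^0$ be a solution as in Proposition \ref{local}(3). Let $u^0+g_1$ and $u^0+g_2$ be the solutions obtained by adding the constants $1$ and $\ii$ to $v_2(t_0)$. Let $G$ be the real matrix with columns $g_1,g_2$. We call $(u^0,G)$ a \emph{frame}. It is \emph{standard} if $u^0$ starts from $(v_1,v_2)(t_0)=0$. By interpolation, with a larger $m$,
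\begin{equation}\label{Ghol}
\|G(t)-1\|_{\cC^{7/8}}\le M^m|t-t_0|^{1/24},\qquad|G(z)-G(z')|\le M^m\|z-z'\|^{1/2}.
\end{equation}
We shorten the interval so that $|G-1|\le\frac12$. The \emph{coordinate} of $u$ is
\[
w=G^{-1}(u-u^0).
\]
Put $N_2(y)=-\nu(2u^0|y|^2+\overline{u^0}y^2)$, and let $H$ be the matrix with columns $N_2(g_j)+N(g_j)$. Define $\bY=(\bA,\bB,\bP_1,\bP_2,\bP_3)$ by
\begin{gather*}
\bA=G^{-1}aG-a,\qquad\bB=2G^{-1}a\nabla G,\qquad\bP_1(w)=-G^{-1}Hw,\\
\bP_2(w)=G^{-1}N_2(Gw),\qquad\bP_3(w)=G^{-1}N(Gw)-N(w).
\end{gather*}
Here $\bP_j$ is a homogeneous polynomial of degree $j$, which we identify with its coefficients. Set
\begin{gather*}
\cE(w)=\bA\Delta w+\bB\cdot\nabla w+\bP_1(w)+\bP_2(w)+\bP_3(w),\\
\|\bY\|=\sup_t\big(\|\bA\|_{\cC^{7/8}}+\|\bB\|_{\cC^{-1/8}}+\|\bP_1\|_{\cC^{-5/8}}+\|\bP_2\|_{\cC^{-5/8}}+\|\bP_3\|_{L^\infty}\big).
\end{gather*}
The distribution $u^0\in C_t\cC^{-5/8}$ enters $\bY$ only linearly. By \eqref{B1}, $\bY$ is therefore well defined and continuous in the data, and $\|\bY\|$ is bounded by a power of $M$.

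\begin{lemma}\label{transform}
Let $X=X^\epsilon$ and let $f$ be bounded. Then $u$ solves \eqref{rcgl} with $\xi^\epsilon+f$ in place of $\xi^\epsilon$ if and only if
\begin{equation}\label{weq}
\cL w=N(w)+\cE(w)+G^{-1}f .
\end{equation}
This remains true if $G$ and $H$ are multiplied on the right by the same constant invertible matrix.
\end{lemma}

\begin{proof}
Let $\Gamma=DN(u^0)+\nu(1+C^\epsilon)$, a real-linear map. The equation for $y=u-u^0$ is
\begin{equation}\label{yeq}
\cL y=\Gamma y+N_2(y)+N(y)+f .
\end{equation}
Applied to $g_1$ and $g_2$ with $f=0$, it gives $\cL G=\Gamma G+H$. This identity is preserved by right multiplication. Hence
\[
\cL(Gw)=\Gamma Gw+Hw+G\partial_tw-aG\Delta w-2a\nabla G\cdot\nabla w .
\]
Insert this in \eqref{yeq}. The terms with $\Gamma$ cancel, and multiplication by $G^{-1}$ gives \eqref{weq}.
\end{proof}

The function $w^{z,r}$ solves an equation of the same form. Its coefficients $\bY^{z,r}$ are $(\bA,r\bB,r^2\bP_1,r\bP_2,\bP_3)$, read in the new variables. For $r\le1$ and $\alpha>0$ we have $\|g(r\,\cdot)\|_{\cC^{-\alpha}}\lesssim r^{-\alpha}\|g\|_{\cC^{-\alpha}}$. So the three middle components have norm $O(r^{3/8}\|\bY\|)$, and
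\begin{equation}\label{scaling}
\|\bY^{z,r}\|\lesssim\sup(|\bA|+|\bP_3|)+r^{3/8}\|\bY\|.
\end{equation}
By \eqref{Ghol}, for every $\delta>0$ there is $m$ such that, with $r_0=M^{-m}$, the frame restricted to $[t_0,t_0+r_0^2]$ satisfies
\begin{equation}\label{small}
|G-1|\le\delta,\qquad\|\bY^{z,r}\|\le\delta\quad\text{for all $z$ and all $r\le r_0$.}
\end{equation}

Finally, \eqref{B1} and \eqref{B2} show that $\bA\Delta+\bB\cdot\nabla$ maps $\cB_p^{5/4}$ to $\cB_p^{-3/4}$ with norm $O(\|\bY\|)$. Hence there is $\delta_0\in(0,\frac12]$ such that, if $\|\bY\|\le\delta_0$ and $p\in\{\frac43,\infty\}$,
\begin{equation}\label{schauder}
\|g\|_{L^p\cB_p^{5/4}}\lesssim\|(\cL-\bA\Delta-\bB\cdot\nabla)g\|_{L^p\cB_p^{-3/4}}
\end{equation}
for all $g$ as in \eqref{B4} for which the left side is finite.

\section{Proof of global existence and partial regularity}\label{s3}

For $0<\delta\le\delta_0$, let $\cW(\delta)$ be the set of all functions $w^{z,r}$ obtained as follows. The function $w$ is the coordinate of a weak solution of \eqref{rcgl}, for any $\epsilon$ and any realization, in a standard frame on $[t_0,t_1]$ which satisfies \eqref{small} for some $r_0\ge r$. Moreover $\overline{Q_r(z)}\subset(t_0,t_1]\times\R^3$. Thus
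\[
w\in\cW(\delta),\quad Q_r(z)\subset Q_1\quad\Longrightarrow\quad w^{z,r}\in\cW(\delta).
\]

The frame of an element $w\in\cW(\delta)$ is smooth in space, and $G$ is $C^1$ in time. By \eqref{yeq}, $y=Gw$ satisfies
\begin{equation}\label{qual}
|\cL y-N(y)|\le C_w(1+|y|^2)
\end{equation}
with a finite constant $C_w$ which is not uniform. We use \eqref{qual} only qualitatively. It shows that $\partial_tw\in L^2H^{-1}+L^{4/3}$ locally, so $w\in C_tL^2_{\mathrm{loc}}$ and the equation may be tested against $w$ times a cutoff. Together with \eqref{B4}, it also gives the finiteness required in \eqref{schauder}.

By a cutoff we mean a smooth function $0\le\chi\le1$ on $Q_1$ which vanishes near the parabolic boundary.

\subsection{The energy estimate}

\begin{proposition}\label{energy}
The following hold if $\delta_0$ is small enough.
\begin{enumerate}[(1)]
\item For each $\rho<1$ and all $w\in\cW(\delta_0)$,
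\[
\sup_{-\rho^2\le t\le0}\int_{B_\rho}|w(t)|^2+\int_{Q_\rho}\big(|\nabla w|^2+|w|^4\big)\le C_\rho .
\]
For each cutoff $\chi$, the functions $\chi w$ are bounded in $L^{4/3}\cB_{4/3}^{5/4}$ and their time derivatives are bounded in $L^{4/3}\cB_{4/3}^{-3/4}$.
\item Every sequence $w_n\in\cW(\delta_0)$ has a subsequence converging in $L^3(Q_\rho)$ for all $\rho<1$. If the coefficients converge to $\bY$, the limit solves $\cL w=N(w)+\cE(w)$. If $w_n\in\cW(\delta_n)$ with $\delta_n\to0$, the limit belongs to $\cW(0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w\in\cW(\delta)$. Put $\mathfrak m(Q)=\int_Q(|\nabla w|^2+|w|^4)$, $D=1+\mathfrak m(\operatorname{supp}\chi)$ and $\tilde w=\chi w$. Then
\begin{multline}\label{loc}
(\cL-\bA\Delta-\bB\cdot\nabla)\tilde w=\chi N(w)+\chi\sum_j\bP_j(w)+w\partial_t\chi\\
-(a+\bA)(2\nabla\chi\cdot\nabla w+w\Delta\chi)-(\bB\cdot\nabla\chi)w .
\end{multline}
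By H\"older's inequality, $\chi w$, $w\nabla\chi$ and $\chi w\otimes w$ have norm $O(D^{3/4})$ in $L^{4/3}W^{1,4/3}$. So \eqref{B2} handles the terms with $\bP_1$, $\bP_2$ and $\bB$ on the right. The other terms are $O(D^{3/4})$ in $L^{4/3}$. By \eqref{schauder} and the equation,
\begin{equation}\label{maxreg}
\|\tilde w\|_{L^{4/3}\cB_{4/3}^{5/4}}+\|\partial_t\tilde w\|_{L^{4/3}\cB_{4/3}^{-3/4}}\lesssim D^{3/4}.
\end{equation}

Now take $\chi=1$ on $Q_{1/2}$ and test the equation against $\chi^4w$ up to time $t$. The terms with derivatives of $\chi$ are bounded by $C\int\chi^3(|w|^2+|w||\nabla w|)$. By Young's inequality they are absorbed, up to an additive constant, by $\int\chi^4(\mu|\nabla w|^2+\Re\nu|w|^4)$. We claim that
\begin{equation}\label{err}
\int_{-1}^0\Big|\int\chi^4w\cdot\cE(w)\,dx\Big|\,dt\lesssim\delta D .
\end{equation}
This is clear for $\bP_3$. For $\bP_j$ with $j=1,2$ it follows from \eqref{B3}, because $\chi^4w^{\otimes(j+1)}$ has norm $O(D)$ in $L^1W^{1,1}$. An integration by parts turns the term with $\bA$ into a term $O(\delta D)$ and a drift term with coefficient $-\nabla\bA$.

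It remains to pair $\bB-\nabla\bA$, which is $O(\delta)$ in $\cC^{-1/8}$, with
\[
\chi^4w\otimes\nabla w=\phi\otimes\nabla\tilde w-\phi\otimes w\nabla\chi,\qquad\phi=\chi^3w .
\]
The last term is $O(D)$ in $L^1W^{1,1}$. For the first,
\begin{align*}
\|\delta_h(\phi\otimes\nabla\tilde w)\|_{L^1}&\le\|\delta_h\phi\|_{L^2}\|\nabla\tilde w\|_{L^2}+\|\phi\|_{L^4}\|\delta_h\nabla\tilde w\|_{L^{4/3}}\\
&\lesssim|h|^{1/4}\big(\|\phi\|_{H^1}\|\tilde w\|_{H^1}+\|\phi\|_{L^4}\|\tilde w\|_{\cB_{4/3}^{5/4}}\big).
\end{align*}
By \eqref{maxreg}, the time integral of the bracket is $O(D)$. So \eqref{B3} gives \eqref{err}, and we have shown
\begin{equation}\label{cacc}
\sup_{-1/4\le t\le0}\int_{B_{1/2}}|w(t)|^2+\mathfrak m(Q_{1/2})\le C+C\delta\,\mathfrak m(Q_1).
\end{equation}

We remove the last term by Simon's absorption argument \cite{Sim97}. Applied to $w^{z,r}$, \eqref{cacc} gives
\[
\mathfrak m(Q_{r/2}(z))\le Cr+C\delta\,\mathfrak m(Q_r(z))\qquad\text{if }Q_r(z)\subset Q_1 .
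\]
Let $S<\infty$ be the supremum of the left side over these cylinders. Each $Q_{r/2}(z)$ is covered by a bounded number of cylinders $Q_{r/8}(z_i)$ with $Q_{r/2}(z_i)\subset Q_1$. Since $\mathfrak m(Q_{r/4}(z_i))\le S$, we get $S\le C+C\delta S$. Hence $S\le C$ for small $\delta$. A covering of $Q_\rho$, with \eqref{cacc} and \eqref{maxreg}, proves (1).

By (1) and the Aubin-Lions lemma, a subsequence converges in $L^2(Q_\rho)$ and hence in $L^3(Q_\rho)$. Then $\chi w_n$, $\chi w_n^{\otimes2}$ and $\chi w_n^{\otimes3}$ converge weakly in $L^{4/3}\cB_{4/3}^{5/4}$, $L^{4/3}W^{1,4/3}$ and $L^{4/3}$, respectively. By \eqref{B1} and \eqref{B2}, every term of the equation passes to the limit. This proves (2).
\end{proof}

\subsection{Estimates without rough coefficients}

The next two lemmas are of a classical kind; compare \cite{DGL94} and \cite{Yan99}.

\begin{lemma}\label{Lq}
The inequality \eqref{pstar} holds.
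\end{lemma}

\begin{proof}
Let $2\le q<2+2\mu(\mu+|a|)$. The upper bound is equivalent to $q\mu>(q-2)|a|$. For $w\in\cW(0)$ put $\omega=(|w|\wedge k)^{q-2}$. The map $w\mapsto\omega w$ is Lipschitz, and it is the gradient of a function lying between $0$ and $\omega|w|^2$. On $\{|w|<k\}$,
\[
\nabla(\omega w)=\tfrac q2\omega\nabla w+\tfrac{q-2}2\omega\frac{w^2}{|w|^2}\nabla\bar w,
\]
and elsewhere $\nabla(\omega w)=\omega\nabla w$. Thus $\nabla(\omega w)\cdot a\nabla w\ge c\,\omega|\nabla w|^2$ with $c>0$. Testing against $\chi^{q+2}\omega w$ gives
\[
\int\chi^{q+2}\omega|w|^4\le C\int\chi^q\omega|w|^2\le CR^{-2}\int\chi^{q+2}\omega|w|^4+CR^q ,
\]
where we split according to whether $\chi|w|>R$. Fix $R$ large and let $k\to\infty$. We obtain $\|w\|_{L^{q+2}(Q_{1/2})}\le C$.
\end{proof}

We write $e(w)=\|w\|_{L^2(Q_1)}$, so that $e(w^{z,r})=r^{-3/2}\|w\|_{L^2(Q_r(z))}$.

\begin{lemma}\label{eps0}
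There is $\varepsilon_0>0$ with the following property. Let $y\in L^4(Q_\rho)$ and $\nabla y\in L^2(Q_\rho)$ for all $\rho<1$. If $0<\varepsilon\le\varepsilon_0$ and
\begin{equation}\label{hyp}
e(y)\le\varepsilon,\qquad|\cL y-N(y)|\le\varepsilon^2+|y|^2,
\end{equation}
then $|y|\le C\varepsilon$ on $Q_{1/4}$.
\end{lemma}

\begin{proof}
Test against $\chi^2y$ and use $|y|^3\le\Re\nu|y|^4+C|y|^2$. This bounds $y$ by $C\varepsilon$ in $L^\infty L^2\cap L^2H^1\subset L^{10/3}$ on $Q_{1/2}$. Hence
\begin{equation}\label{Ly}
\|\cL y\|_{L^{10/9}(Q_{1/2})}\lesssim\varepsilon^2 .
\end{equation}
Let $y_1$ be the convolution of $1_{Q_{1/2}}\cL y$ with the forward fundamental solution of $\cL$. That kernel is $O(\|z\|^{-3})$, so it lies in $L^{5/3,\infty}(\R^4)$. The weak Young inequality gives $\|y_1\|_{L^2}\lesssim\varepsilon^2$. Since $\cL(y-y_1)=0$ in $Q_{1/2}$, we have $|y-y_1|\lesssim\varepsilon$ on $Q_{1/4}$. Therefore
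\[
e(y^{0,\theta})\le C\theta\varepsilon+C\theta^{-3/2}\varepsilon^2\le\theta^{3/4}\varepsilon
\]
if we choose first $\theta$ and then $\varepsilon_0$ small. So $y^{0,\theta}$ satisfies \eqref{hyp} with $\theta^{3/4}\varepsilon$ in place of $\varepsilon$.

After decreasing $\varepsilon_0$, we may iterate this starting from $y^{z,1/2}$, for any $z\in Q_{1/2}$. Then \eqref{Ly} yields $\int_{Q_r(z)}|\cL y|\lesssim r^{7/2}\varepsilon^2$ for $r\le\frac14$. Summing over dyadic shells gives $|y_1(z)|\lesssim\varepsilon^2$.
\end{proof}

\subsection{Partial regularity}

Put $\varrho_w=|w|+|\nabla w|^{1/2}$. This quantity scales like $w$.

\begin{proposition}\label{eps}
There are $\varepsilon_*,\delta_*>0$ such that $w\in\cW(\delta_*)$ and $e(w)\le\varepsilon_*$ imply $\varrho_w\le16$ on $\overline{Q_{1/8}}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} There is $\varepsilon_1>0$ such that $e(w)\ge\varepsilon_1$ whenever $w\in\cW(\delta_0)$, $w$ and $\nabla w$ are continuous on $\overline{Q_1}$, $\varrho_w\le2$ there, and $\varrho_w(0)=1$.

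Indeed, the right side of \eqref{loc} is then bounded in $L^\infty\cC^{-3/4}$. By \eqref{schauder}, $\chi w$ is bounded in $L^\infty\cC^{5/4}$ and $\partial_t(\chi w)$ in $L^\infty\cC^{-3/4}$. By interpolation, the pairs $(w,\nabla w)$ are equicontinuous on $\overline{Q_{1/2}}$. None of their limit points is zero, and the claim follows.

\emph{Step 2.} By Lemma \ref{eps0} there is $\theta\in(0,\frac14)$ such that $e(w^{0,\theta})\le\varepsilon/2$ for all $w\in\cW(0)$ with $e(w)\le\varepsilon\le\varepsilon_0$. Fix $\varepsilon$ with $2\theta^{-3/2}\varepsilon\le\varepsilon_0\wedge\varepsilon_1$. By Proposition \ref{energy}(2) and contradiction, there is $\delta_*$ such that
\[
w\in\cW(\delta_*),\quad e(w)\le\varepsilon\quad\Longrightarrow\quad e(w^{0,\theta})\le\varepsilon .
\]
Put $\varepsilon_*=2^{-3/2}\varepsilon$, and let $w$ be as in the statement. Iterating from $w^{z,1/2}$, we get
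\begin{equation}\label{allscales}
e(w^{z,r})\le\theta^{-3/2}\varepsilon,\qquad z\in\overline{Q_{1/2}},\quad r\le\tfrac12 .
\end{equation}

\emph{Step 3.} Let $y=Gw$. By \eqref{qual} and \eqref{allscales}, $y^{z,r}$ satisfies \eqref{hyp} with $\varepsilon_0$ when $r$ is small in terms of $C_w$. So $y$ and $\cL y$ are bounded on $Q_{1/2}$. It follows that $w$ and $\nabla w$ are continuous on $\overline{Q_{1/4}}$.

\emph{Step 4.} We make the bound uniform by a doubling argument, as in \cite{PQS07}. Let $d(z)=(\frac14-|x|)\wedge(t+\frac1{16})^{1/2}$, and let $z_0$ maximize $d\varrho_w$ on $\overline{Q_{1/4}}$. Suppose that the maximum exceeds $2$. Then $r=1/\varrho_w(z_0)<d(z_0)/2$. On $Q_r(z_0)$ we have $d\ge d(z_0)/2$, and hence $\varrho_w\le2/r$. Step 1 gives $e(w^{z_0,r})\ge\varepsilon_1$, contrary to \eqref{allscales}. Thus $d\varrho_w\le2$, while $d\ge\frac18$ on $\overline{Q_{1/8}}$.
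\end{proof}

A \emph{cell} of side $r$ is a set $R=[t-r^2,t]\times(x+[0,r]^3)$. We write $w^R=w^{(t,x),16r}$. For an integer $L$, the cell splits into $L^5$ \emph{children} of side $r/L$.

\begin{proposition}\label{count}
For $2<p<p_*$ there are $L\ge4$ and $\delta>0$ with the following property. Let $R$ be a cell of side $r$ with $w^R\in\cW(\delta)$, and let $k\ge1$. Then $\varrho_w\le L^k/r$ on $R$ outside at most $L^{(5-p)k}$ descendants of $R$ of side $rL^{-k}$.
\end{proposition}

\begin{proof}
Call a cell $R'$ bad if $e(w^{R'})>\varepsilon_*$. For the children of $R$ we have $w^{R'}=(w^R)^{z_i,1/L}$. The points $z_i\in\overline{Q_{1/8}}$ depend only on $L$. The cylinders $Q_{1/L}(z_i)$ lie in $Q_{1/2}$, and their overlap is bounded independently of $L$.

Fix $p'\in(p,p_*)$. If $v\in\cW(0)$ and $e(v^{z_i,1/L})\ge\varepsilon_*$, then $\int_{Q_{1/L}(z_i)}|v|^{p'}\gtrsim L^{p'-5}$. By the definition of $p_*$, this happens for at most $CL^{5-p'}$ indices. Choose $L$ so that $CL^{5-p'}\le L^{5-p}$.

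By Proposition \ref{energy}(2) and contradiction, there is $\delta\le\delta_*$ such that $R$ has at most $L^{5-p}$ bad children whenever $w^R\in\cW(\delta)$. The same then holds for every descendant of $R$. So at most $L^{(5-p)k}$ cells of generation $k$ are bad together with all their ancestors of generations $1,\dots,k-1$. Every other point of $R$ lies in a cell of generation at most $k$ which is not bad, and Proposition \ref{eps} applies to that cell.
\end{proof}

\subsection{Convergence of the approximations}

\begin{proof}[Proof of Theorem \ref{main1}]
Write $X^n=X^{\epsilon_n}$, and let $K_n$ denote constants of the form $C(1+\|X^n\|_{T+1})^m$. Take $\delta$ from Proposition \ref{count}, and $r_0\ge1/K_n$ from \eqref{small}.

\emph{Uniform bounds.} For $t\in(0,T]$, use the standard frame starting at $(t-r_0^2)\vee0$, and let $w$ be the coordinate of $u^n$. Put $r_t=\frac12(r_0\wedge\sqrt t)$. Then $w^{(t,x),r}\in\cW(\delta)$ for all $x$ and all $r\le r_t$. By Proposition \ref{energy},
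\[
\int_{B_{r/2}(x)}|w(t)|^2\le Cr,\qquad r\le r_t .
\]
So the average of $|Gw(t)|$ over any ball of radius $r$ is at most $C/(r\wedge r_t)$. The $j$-th Littlewood-Paley block of $Gw(t)$ is therefore bounded by $C(2^j+1/r_t)$. Hence
\begin{equation}\label{cdi}
\|u^n(t)\|_{\cC^{-1}}\le K_nt^{-1/2}.
\end{equation}

\emph{Tightness.} The laws of $X^n$ are tight. It suffices to show that weak solutions whose driving vectors lie in a compact set form a relatively compact subset of $C([0,T],\cC^\beta)$, $\beta<-1$. On a uniform initial interval this follows from Proposition \ref{local}(2) and weak-strong uniqueness.

The remaining times are covered by finitely many frames, each used away from its initial time. In each of them the functions $u^0$ form a relatively compact set. By Proposition \ref{energy}(1), $w$ is bounded in $L^\infty_tL^2$ and is $\frac14$-H\"older in time with values in $\cB_{4/3}^{-3/4}(\T^3)$. By \eqref{B1} and \eqref{Ghol}, $Gw$ is equicontinuous in the latter space, which embeds in $\cC^{-3}$. It is also bounded in $\cC^{-1}$. Interpolation and the Arzel\`a-Ascoli theorem give the claim.

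\emph{The limit.} By Skorokhod's theorem, we may assume that $(u^n,X^n)\to(u,X)$ almost surely along a subsequence. We argue pathwise, with a bound $M$ valid for all large $n$. The standard frames and their coefficients converge. By Proposition \ref{energy}(2), the coordinates $w^n$ converge in $L^3_{\mathrm{loc}}$ to the coordinate $w$ of $u$, and (4) holds. Assertion (1) follows from \eqref{cdi}.

Cover $[1/T,T]\times\T^3$ by at most $K$ cells of side $r\ge1/K$ to which Proposition \ref{count} applies. For each $k$ there are only finitely many possible exceptional families. By a diagonal argument we may assume that these families are eventually independent of $n$. Since $|u^0-Z|\le K$, we obtain
\[
|u-Z|\le KL^k\quad\text{outside at most $KL^{(5-p)k}$ closed cells of side $rL^{-k}$.}
\]
These cells cover $\cS$ in $(1/T,T)\times\T^3$, and their total volume is at most $KL^{-pk}$. This gives the covering bound and a bound in weak $L^p$. As $p<p_*$ is arbitrary, (2) follows.

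Let $t_0>0$ be regular, and choose a frame containing $t_0$ in its interior. Then $w$ is bounded near $\{t_0\}\times\T^3$. For a small $r$ we thus have $e(w^{(t_0,x),r})\le\varepsilon_*/2$ for all $x$. For large $n$ the same holds for $w^n$, with $\varepsilon_*$ in place of $\varepsilon_*/2$. By Proposition \ref{eps}, $w^n(t_0)$ is bounded in $W^{1,\infty}$. So $u^n(t_0)$ is bounded in $\cC^{-5/8}$, and it converges to $u(t_0)$ in $\cC^{\eta_0}$. For $t_0=0$ this convergence is trivial.

Weak-strong uniqueness and Proposition \ref{local}(2) now identify $u$ with the local solution on $[t_0,\Ts)$. All times in $(t_0,\Ts)$ are regular. If $\Ts$ were finite and regular, then $u$ would remain bounded in $\cC^{\eta_0}$ up to $\Ts$, which is impossible. This proves (3).
\end{proof}

\section{Blow-up of CGL}\label{s4}

Our second main result concerns the local solutions of Proposition \ref{local}.

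\begin{theorem}\label{main2}
There is $\sigma_0>0$ such that the following hold whenever
\begin{equation}\label{range}
0<\mu\le\sigma_0,\qquad\Im\nu<0,\qquad0<\Re\nu\le\sigma_0|\Im\nu| .
\end{equation}
\begin{enumerate}[(1)]
\item Almost surely, for every $T>0$ there is $u_0\in Z(0)-\nu W(0)+\cC^{5/4}$ such that $\Ts<T$ and $\limsup_{t\uparrow\Ts}\|u(t)\|_{\cC^\beta}=\infty$ for every $\beta>-1$.
\item For each $\beta>-1$ there is $m<\infty$ with the following property. For every deterministic $u_0\in\cC^\eta$, $\eta>-\frac23$, and every $T>0$, there are $t_0,c>0$ such that
\[
\boldsymbol P\Big(\sup_{t_0\le t<T\wedge\Ts}\|u(t)\|_{\cC^\beta}>R\Big)\ge cR^{-m},\qquad R\ge1 .
\]
\end{enumerate}
\end{theorem}

By (2), under \eqref{range} the space $\cC^{-1}$ in Theorem \ref{main1}(1) cannot be replaced by any $\cC^\beta$ with $\beta>-1$, whatever the initial value. The proof perturbs the following solution of the noiseless equation, which is constructed in Appendix \ref{sA}.

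\begin{proposition}\label{profile}
Assume \eqref{range} with $\sigma_0$ small. There are $b>0$ and a smooth function $V\ne0$ on $\R^3$, with $|\nabla^jV(x)|\lesssim(1+|x|)^{-1}$ for $j\le2$, such that
\[
U(t,x)=\lambda^{-1-\ii/b}V(x/\lambda),\qquad\lambda=\sqrt{-2bt},
\]
solves $\cL U=N(U)$ for $t<0$.
\end{proposition}

\subsection{The linearized equation}

Let $\theta=e^{-2\pi bl}$ with a large integer $l$, so that $U^{0,\theta}=U$. Let $J=[-1,-\theta^2]$, and put
\[
\zeta(t)=1\wedge\frac{1+t}{1-\theta^2},\qquad\tilde U=\zeta U,\qquad\phi_0=\cL\tilde U-N(\tilde U).
\]
The function $\phi_0$ is bounded and supported in $J\times\R^3$. On $[-1,0)\times\R^3$ we use the norms
\begin{align*}
\|h\|_\cH&=\sup_{n\ge0}\theta^{-\gamma n}\|h^{0,\theta^n}\|_{L^\infty(J,\cC^{5/4})},\\
\|F\|_\cF&=\sup_{n\ge0}\theta^{-\gamma n}\|\theta^{2n}F^{0,\theta^n}\|_{L^\infty(J,\cC^{-3/4})}.
\end{align*}
We refer to the $n$-th rescaled picture as \emph{level $n$}. The next lemma is a Lyapunov-Perron construction.

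\begin{lemma}\label{linear}
One can choose $\theta$, $\gamma\in(0,\frac18)$ and bounded functions $\phi_1,\dots,\phi_k$ supported in $J\times\R^3$ so that there is a bounded linear map $\cF\ni F\mapsto(g,h,\alpha)\in\cH^2\times\R^k$ with
\[
\cL g=F,\qquad\cL h=DN(\tilde U)h+F+\sum_{j=1}^k\alpha_j\phi_j,\qquad g(-1)=h(-1)=0 .
\]
\end{lemma}

\begin{proof}
Let $\cM$ be the real-linear operator on $\cC^{5/4}(\R^3)$ which sends $h(-1)$ to $h^{0,\theta}(-1)$, for solutions of $\cL h=DN(U)h$. Define $\cM_0$ likewise for $\cL h=0$. Then $\|\cM_0\|\le C\theta$ with $C$ independent of $\theta$. Fix $\theta$ with $C\theta\le\theta^{1/2}$. The bound on $g$ follows from this and \eqref{B4}, by summing a geometric series.

By Duhamel's formula, $\cM-\cM_0$ maps the unit ball to functions which are bounded in $\cC^{3/2}$ and uniformly $O((1+|x|)^{-2})$. It is therefore compact. Hence the spectrum of $\cM$ in $\{|\cdot|\ge\theta^{1/8}\}$ consists of finitely many eigenvalues of finite multiplicity. Choose $\gamma$ so that none has modulus $\theta^\gamma$. Let $\Pi$ be the Riesz projection for those of larger modulus, and let $e_1,\dots,e_k$ be a real basis of its range.

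Let $h_j$ solve $\cL h_j=DN(U)h_j$ with $h_j(-1)=e_j$. Put $\phi_j=(\cL-DN(\tilde U))(\zeta h_j)$ on $J$, and $\phi_j=0$ afterwards. For any $\alpha$, the values $\psi_n=h^{0,\theta^n}(-1)$ satisfy
\[
\psi_1=d_0+\sum_j\alpha_j\cM e_j,\qquad\psi_{n+1}=\cM\psi_n+d_n\quad(n\ge1).
\]
Here $d_n$ is linear in $F$, and $\|d_n\|_{\cC^{5/4}}\lesssim\theta^{\gamma n}\|F\|_\cF$ by \eqref{B4}. The vectors $\cM e_j$ form a basis of the range of $\Pi$. So there is a unique $\alpha$ for which
\[
\Pi\psi_n=-\sum_{j\ge n}\cM^{n-1-j}\Pi d_j
\]
holds for $n=1$, and then it holds for all $n$. By the choice of $\gamma$, this series and the forward Duhamel sum for $(1-\Pi)\psi_n$ are both $O(\theta^{\gamma n}\|F\|_\cF)$. Solving on each level gives the bound on $h$.
\end{proof}

\subsection{Construction of singular solutions}

Fix a smooth function $0\le\chi\le1$ supported in $B_{1/4}$ and equal to $1$ on $B_{1/8}$. Functions containing a factor $\chi$, or a derivative of $\chi$, are extended periodically. Given $z_*=(t_*,0)$ and $\rho\in(0,1)$, put $r_n=\rho\theta^n$ and
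\[
\phi_\alpha=\phi_0+\sum_j\alpha_j\phi_j,\qquad f_\alpha(t,x)=\rho^{-3}\chi(x)\,\phi_\alpha\Big(\frac{t-t_*}{\rho^2},\frac x\rho\Big).
\]
The force $f_\alpha$ is bounded and vanishes outside the time interval $t_*+\rho^2J$.

\begin{proposition}\label{singular}
Let $M\ge1$, and let $\rho$ be small in terms of $M$. Suppose that $\bY$ and $G$ are given on $[t_*-\rho^2,t_*]\times\T^3$, with
\begin{equation}\label{normalized}
\|\bY\|\le M,\qquad|\bA|+|\bP_3|+|G^{-1}-1|\le M(\rho\wedge\|z-z_*\|)^{1/2}.
\end{equation}
Then for some $|\alpha|\le1$ the equation \eqref{weq} with $f=f_\alpha$ has a solution on $[t_*-\rho^2,t_*)$ with zero initial value, such that
\begin{align*}
\|w^{z_*,r_n}\|_{L^\infty(J,\cC^{5/4})}&\le C&&(n\ge0),\\
|w^{z_*,r_n}-U|&\le C\theta^{\gamma n}\quad\text{on }J\times B_{1/(8r_n)}&&(n\ge1).
\end{align*}
The constant $C$ depends only on $\mu$ and $\nu$.
\end{proposition}

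\begin{proof}
Rescale by $\rho$ around $z_*$, so that the period is $1/\rho$, and write $\chi$ for $\chi(\rho\,\cdot)$. Put $\delta=M\rho^{3/8}$. By \eqref{scaling}, the coefficients have norm $O(\delta)$ on every level. For a periodic $F\in\cF$, take $(g,h,\alpha)$ from Lemma \ref{linear} and set
\[
v=\tilde U+h-g,\qquad w=g+\chi v .
\]
Then $w$ is periodic. It solves the equation precisely when $F=\Psi(F)$, where
\begin{multline*}
\Psi(F)=\big[N(w)-\chi N(\tilde U)-\chi DN(\tilde U)h\big]+\cE(w)\\
+(G^{-1}-1)\chi\phi_\alpha+a(2\nabla\chi\cdot\nabla v+v\Delta\chi).
\end{multline*}
Let $\|F\|_\cF\le s\le1$. We estimate these terms in $L^\infty(J,\cC^{-3/4})$ on level $n$.
\begin{itemize}
\item Where $\chi=1$, we have $w=\tilde U+h$, so the bracket is $O(s^2\theta^{2\gamma n})$. In the rest of the period cell $|\tilde U|\lesssim r_n$, so the bracket is $O((r_n+s\theta^{\gamma n})^3)$.
\item By \eqref{B1} and \eqref{B2}, $\cE(w)-\cE(\chi\tilde U)=O(\delta s\theta^{\gamma n})$.
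\item In $\cE(\chi\tilde U)$, the terms with $\bB$, $\bP_1$, $\bP_2$ are $O(Mr_n^{3/8})$. By \eqref{normalized}, $|\bA|+|\bP_3|\lesssim Mr_n^{1/2}(1+|x|)^{1/2}$ on level $n$, and the decay of $V$ compensates this growth. So $\cE(\chi\tilde U)=O(\delta\theta^{3n/8})$.
\item The term with $\phi_\alpha$ is $O(\delta)$ and occurs only on level $0$.
\item The last term is $O(r_n)$, because of the derivatives of $\chi$.
\end{itemize}
Hence $\|\Psi(F)\|_\cF\le C(\delta+s^2)$. Each term is a polynomial in $(g,h,\alpha)$, and the same estimates for differences bound the Lipschitz constant of $\Psi$ by $C(\delta+s)$. Choose first $s$ and then $\delta$ small. Then $\Psi$ is a contraction of the ball of radius $s$, and its fixed point has the required properties.
\end{proof}

We also need stability on a single level.

\begin{lemma}\label{stable}
Let $\|\bY\|,\|\bY'\|\le\delta_0$ on $J$, with $\delta_0$ small. Let $w$ solve $\cL w=N(w)+\cE(w)+F$ with $\|w\|_{L^\infty(J,\cC^{5/4})}\le M$. Put
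\[
d=\|\psi-w(-1)\|_{\cC^{5/4}}+\|F'-F\|_{L^\infty(J,\cC^{-3/4})}+\|\bY'-\bY\|.
\]
If $d\le1/C_M$, the equation with data $(\psi,F',\bY')$ has a unique solution $w'\in L^\infty(J,\cC^{5/4})$, and $\sup_J\|w'-w\|_{\cC^{5/4}}\le C_Md$.
\end{lemma}

\begin{proof}
Solve for $w'-w$ by contraction on an interval $I\subset J$. The terms with $\bA$ and $\bB$ are small, as in \eqref{schauder}. The map $N+\sum_j\bP_j$ is Lipschitz on bounded sets from $\cC^{5/4}$ to $\cC^{-5/8}$, so its Duhamel integral gains a factor $|I|^{1/16}$. Thus $|I|$ depends only on $M$, and we iterate.
\end{proof}

\subsection{Return to the stochastic equation}

Fix a sequence $\epsilon\to0$ along which $X^\epsilon\to X$ almost surely. Consider a frame starting at a time $t_0\in[t_*-\rho^2,t_*)$. Multiply $G$ and $H$ on the right by $G(z_*)^{-1}$, and multiply their approximations by the same matrix. Extend the frame to $t<t_0$ by its value at $t_0$. By \eqref{Ghol}, the condition \eqref{normalized} then holds for small $\rho$, with a constant depending only on the bound in Proposition \ref{local}(3). We use this normalization below.

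Fix also $\varphi\in C_c^\infty(\R^3)$ with $\int U(-1)\varphi=2$, and put $\tau_n=t_*-r_n^2$.

\begin{proof}[Proof of Theorem \ref{main2}(1)]
Take the standard frame with $t_0=0$, a small $\rho$, and $t_*=\theta^2\rho^2<T$. The force $f_\alpha$ vanishes for $t>0$. So the solution $w$ of Proposition \ref{singular} solves the unforced equation on $[0,t_*)$.

Let $t<t_*$. Apply Lemma \ref{stable} on finitely many levels. For small $\epsilon$ it gives solutions $w^\epsilon\to w$ on $[0,t]$ of the equations with coefficients $\bY^\epsilon$ and initial value $w(0)$. By Lemma \ref{transform}, $u^{0,\epsilon}+G^\epsilon w^\epsilon$ is a bounded, hence classical, solution of \eqref{rcgl}. It converges to $u=u^0+Gw$ in $\cC^{-5/8}$, uniformly on $[0,t]$. By Proposition \ref{local}(2), $u$ is the local solution on $[0,t_*)$. Its initial value has the stated form, since $G(0)$ is a constant matrix.

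Because $G(z_*)=1$ and $u^0$ is bounded in $\cC^{-5/8}$,
\begin{equation}\label{test}
r_n\int u(\tau_n,r_nx)\varphi(x)\,dx\longrightarrow2 .
\end{equation}
For $-1<\beta<0$ the left side is $O(r_n^{1+\beta}\|u(\tau_n)\|_{\cC^\beta})$. So these norms diverge, and $\Ts=t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
We may assume $\beta<0$. By Proposition \ref{local} there are deterministic $t_0\in(0,T)$ and $M$ such that the event
\[
\Omega_0=\{\text{the solution exists at $t_0$, and }\|(v_1,v_2)(t_0)\|_{\mathcal V}+\|X\|_{t_0+1}\le M\}
\]
has probability at least $\frac12$. On $\Omega_0$ use the frame starting at $t_0$ with $u^0=u$. Take $\rho$ small and deterministic, and $t_*=t_0+\rho^2<T$. The forces $f_\alpha$ are then deterministic.

Let $w_\alpha$ solve \eqref{weq} with $f=f_\alpha$ and $w_\alpha(t_0)=0$, and put $u_\alpha=u+Gw_\alpha$. Let $E_n$ be the set of $(\omega,\alpha)\in\Omega_0\times\{|\alpha|<2\}$ for which $w_\alpha$ exists up to $\tau_n$ and
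\[
\Big|r_n\int u_\alpha(\tau_n,r_nx)\varphi(x)\,dx\Big|>1 .
\]
By Lemma \ref{stable} this is an open condition on the frame and on $\alpha$, so $E_n$ is measurable.

Proposition \ref{singular} gives a parameter $\alpha(\omega)$ for which $u_{\alpha(\omega)}$ satisfies \eqref{test}, uniformly on $\Omega_0$. Apply Lemma \ref{stable} on the levels $0,\dots,n-1$. For large $n$, it shows that $(\omega,\alpha)\in E_n$ whenever $|\alpha-\alpha(\omega)|\le cC_0^{-n}$, where $C_0$ depends only on $\mu$ and $\nu$. So the product measure of $E_n$ is at least $cC_0^{-kn}$.

Fix $|\alpha|<2$. By the Cameron-Martin theorem, the law of $\xi+f_\alpha$ has a density with respect to that of $\xi$, bounded in $L^2$ uniformly in $\alpha$. In particular the driving vectors of $\xi^\epsilon+f_\alpha^\epsilon$ converge almost surely. The smeared force $f_\alpha^\epsilon$ vanishes before $t_0$ and tends to $f_\alpha$ in $L^\infty\cC^{-3/4}$. So the argument of part (1) applies. For almost every $\omega$ with $(\omega,\alpha)\in E_n$, the local solution driven by $\xi+f_\alpha$ from $u_0$ equals $u_\alpha$ on $[t_0,\tau_n]$.

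Let $A_n$ be the event in the statement with $R=c\,r_n^{-1-\beta}$, viewed as a set of noises. By Fubini's theorem and the Cauchy-Schwarz inequality,
\[
cC_0^{-kn}\le\int_{|\alpha|<2}\boldsymbol P(\xi+f_\alpha\in A_n)\,d\alpha\le C\boldsymbol P(A_n)^{1/2}.
\]
This proves the assertion with $m=2k\log C_0/((1+\beta)|\log\theta|)$.
\end{proof}

\appendix
\section{A self-similar profile}\label{sA}

We prove Proposition \ref{profile}. The computations of \cite{PS01} suggest a branch of profiles which tends to the ground state of the Schr\"odinger equation as the dissipation vanishes. We construct such profiles by a Lyapunov-Schmidt reduction.

Let $\Phi$ be the positive radial solution of $\Delta\Phi-\Phi+\Phi^3=0$ on $\R^3$. It decays exponentially with its derivatives. Put
\[
L_+=1-\Delta-3\Phi^2,\qquad L_-=1-\Delta-\Phi^2 .
\]
On real radial functions in $H^2$, we have $\ker L_+=\{0\}$ and $\ker L_-=\R\Phi$ \cite{Wei85,Kwo89}. All functions below are radial.

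After multiplying $U$ by a constant we may assume $\nu=\sigma-\ii$, with $0<\sigma\le\sigma_0$. With $\Lambda=1+x\cdot\nabla$, the equation for $V$ is
\[
A_bV=N(V),\qquad A_b=\ii+b\Lambda-a\Delta .
\]
Set $\varepsilon=2(\mu\|\nabla\Phi\|_2^2+\sigma\|\Phi\|_4^4)/\|\Phi\|_2^2$, which is comparable to $\mu+\sigma$, and let $b\in[\varepsilon/2,2\varepsilon]$. All limits as $\varepsilon\to0$ are uniform in the parameters.

\emph{Step 1: the resolvent.} A right inverse of $A_b$ is $R=\int_0^\infty e^{-\ii s}S_s\,ds$, where
\[
S_sF(x)=e^{-bs}(e^{\tau a\Delta}F)(e^{-bs}x),\qquad\tau=\frac{1-e^{-2bs}}{2b}\approx s\wedge b^{-1}.
\]
The operator $e^{\tau a\Delta}$ is a contraction of $L^2$, and its kernel is bounded by $\tau^{-3/2}$. By interpolation $\|S_s\|_{L^{4/3}\to L^4}\le e^{-bs/4}\tau^{-3/4}$, so
\begin{equation}\label{Rbound}
\|R\|_{L^{4/3}\to L^4}\lesssim\varepsilon^{-1/4}.
\end{equation}
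Moreover
\[
\|\Phi S_sF\|_2\lesssim(e^{bs/2}\wedge e^{-bs}\tau^{-3/2})\|F\|_{L^1\cap L^2},\qquad\int_{s_0}^\infty e^{-bs}\tau^{-3/2}ds\lesssim s_0^{-1/2}+b^{1/2}.
\]
For fixed $s>0$, the kernel of $\Phi S_s\Phi$ tends to that of $\Phi e^{\ii s\Delta}\Phi$ in $L^2(\R^6)$, by dominated convergence. Put $R_0=(\ii-\ii\Delta)^{-1}$. It follows that, as $\varepsilon\to0$,
\[
T:=\Phi R\Phi\longrightarrow T_0:=\Phi R_0\Phi
\]
in the operator norm of $L^2$. Likewise $\Phi RF\to\Phi R_0F$ in $L^2$ for each $F\in L^1\cap L^2$. The same bounds show that $T$ is norm continuous in $b$, and that $R:L^{4/3}\to L^4$ is strongly continuous in $b$.

\emph{Step 2: the linear problem.} Write $\mathsf Jh=2h+\bar h$. Given $F\in L^{4/3}$, we look for $(h,\ell)\in L^4\times\R$ with
\begin{equation}\label{aug}
h=R(\ii\Phi^2\mathsf Jh+\ell\Phi^3+F),\qquad\Im\int\Phi^3h=0 .
\end{equation}
In terms of $g=\Phi h\in L^2$ this reads
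\[
\Big(g-T(\ii\mathsf Jg+\ell\Phi^2),\ \Im\int\Phi^2g\Big)=(\Phi RF,0).
\]
With $T_0$ in place of $T$, the left side is a compact perturbation of the identity of $L^2\times\R$. The corresponding equation for $h$ is
\begin{equation}\label{limit}
\ii L_+\Re h-L_-\Im h=\ell\Phi^3+F .
\end{equation}
If $F=0$, then $\Re h=0$. Pairing with $\Phi$ gives $\ell=0$, and the constraint then gives $\Im h=0$. So the limit operator is invertible, and \eqref{aug} is uniquely solvable for small $\varepsilon$. With \eqref{Rbound} we obtain
\begin{equation}\label{linbd}
|\ell|\lesssim\|\Phi RF\|_2\lesssim\varepsilon^{-1/4}\|F\|_{4/3},\qquad\|h\|_4\lesssim\varepsilon^{-1/4}\big(\|\Phi RF\|_2+\|F\|_{4/3}\big).
\end{equation}

\emph{Step 3: the nonlinear problem.} Put
\[
E=\mu\Delta\Phi-b\Lambda\Phi-\sigma\Phi^3,\qquad q(h)=N(\Phi+h)-N(\Phi)-\ii\Phi^2\mathsf Jh .
\]
If $(h,\ell)$ solves \eqref{aug} with $F=E+q(h)$, then $V=\Phi+h$ satisfies $A_bV=N(V)+\ell\Phi^3$.

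By Step 1, $\|\Phi RE\|_2+\|E\|_{4/3}\lesssim\varepsilon$. Also $q(0)=0$, and on the unit ball of $L^4$,
\[
\|q(h)-q(h')\|_{4/3}\lesssim(\varepsilon+\|h\|_4+\|h'\|_4)\|h-h'\|_4 .
\]
By \eqref{linbd} we have a contraction of a ball $\|h\|_4\le C\varepsilon^{3/4}$, with Lipschitz constant $O(\varepsilon^{1/4})$. Its fixed point and the number $\ell$ depend continuously on $b$.

Since $\|q(h)\|_{4/3}\lesssim\varepsilon^{3/2}$, the term $q(h)$ contributes $O(\varepsilon^{5/4})$ to $\ell$. By Step 1, the contribution of $E$ is $\ell_0+o(\varepsilon)$, where $\ell_0$ comes from \eqref{limit} with $F=E$. Pair the real part of \eqref{limit} with $\Phi$, and use $\int\Phi\Lambda\Phi=-\frac12\|\Phi\|_2^2$. This gives
\[
\ell\,\|\Phi\|_4^4=-\int E\Phi+o(\varepsilon)=\tfrac12(\varepsilon-b)\|\Phi\|_2^2+o(\varepsilon).
\]
So $\ell$ changes sign on $[\varepsilon/2,2\varepsilon]$ and vanishes for some $b$. We obtain a nonzero solution $V\in L^4$. It is smooth by elliptic regularity, since $W^{2,4/3}_{\mathrm{loc}}\subset L^{12}_{\mathrm{loc}}$.

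\emph{Step 4: decay.} We have
\[
\int_{-1}^0\int_{\R^3}|U|^4=\|V\|_4^4\int_{-1}^0\lambda^{-1}dt<\infty .
\]
Hence there is $R_1$ such that $e(U^{(t,x),1/2})\le\varepsilon_0$ for $|x|=R_1$ and $-\frac12\le t<0$. By Lemma \ref{eps0}, $U$ is bounded at these points. Letting $t\uparrow0$, we get $|V(x)|\lesssim(1+|x|)^{-1}$. Interior estimates for $\cL U=N(U)$ on the cylinders $Q_1(-1,x)$ give the same bound for the derivatives. This proves Proposition \ref{profile}.\qed

\end{document}
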